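\documentclass[12pt,a4paper]{amsart}
\usepackage[top=35mm, bottom=35mm, left=30mm, right=30mm]{geometry}
\usepackage{mathptmx}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Sc}{\mathfrak{S}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Def}{Def}

\begin{document}
\title{On strictly ergodic and proximal models of group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a countably infinite group. We determine the ergodic actions of $G$ for which
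the Jewett--Krieger theorem holds. An ergodic action on $(X,\mu)$ has a uniquely ergodic
topological model if and only if it is weakly contained in the action defined by each invariant
mean on $L^\infty(X,\mu)$. For a free action the model can then be taken minimal, and also
proximal when all non-trivial conjugacy classes of $G$ are infinite. It follows that every free
ergodic action of a Kazhdan group has a strictly ergodic model. In contrast, we construct free
ergodic actions of non-abelian free groups with no uniquely ergodic model. We also characterize
the groups for which every pair in a proximal uniquely ergodic system is Banach proximal.
\end{abstract}
\maketitle

\section{Introduction}
In what follows $G$ is a countably infinite group. A \emph{$G$-system} is a non-empty compact metric
space on which $G$ acts by homeomorphisms, and an \emph{action} is a measure-preserving action of $G$
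on a standard probability space $(X,\mu)$. A \emph{model} of an action is a $G$-system with an
invariant probability measure that makes it isomorphic to the action.

A $G$-system is called \emph{proximal} if $\inf_g d(gx,gy)=0$ for all points $x,y$.
For a single map, Li and Tu~\cite{LT} studied the \emph{Banach proximal} pairs, whose orbits are
$\ep$-close along a set of times of Banach density one for every $\ep>0$. They proved that all
pairs are Banach proximal exactly when the system is proximal and uniquely ergodic, and that the
invariant measure is then a point mass.

Other groups have many more proximal systems. An infinite group is called \emph{ICC} if all its
non-trivial conjugacy classes are infinite. Answering a question of Glasner~\cite{G76}, Frisch,
Tamuz and Vahidi Ferdowsi~\cite{FTV} showed that $G$ has a non-trivial minimal proximal system if
and only if it has an ICC quotient. Free minimal proximal systems of ICC groups were obtained
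in~\cite{GTWZ}. This raises the question of which actions have a model that is minimal, proximal
and uniquely ergodic.

Without proximality the question is classical. By the theorem of Jewett~\cite{J} and
Krieger~\cite{K}, every ergodic transformation has a \emph{strictly ergodic} model, that is, a
minimal and uniquely ergodic one. Weiss and Rosenthal extended this to free ergodic actions of
amenable groups (see~\cite{W85}). For an arbitrary countable group, Weiss~\cite{W12} proved that
every free action has a minimal model; see also~\cite{El}. The proofs of unique ergodicity rest on
Rokhlin towers, and we know of no earlier work that decides whether the Jewett--Krieger theorem
extends to non-amenable groups.

We settle both questions for free actions. Call an action \emph{weakly homogeneous} if every
invariant mean on $L^\infty(X,\mu)$ can imitate the statistics of $\mu$ (Definition~\ref{def:wh}).
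Our main result is that \emph{an ergodic action has a uniquely ergodic model if and only if it is
weakly homogeneous. If the action is also free, the model can be chosen strictly ergodic, and if
moreover $G$ is ICC, it can be chosen strictly ergodic and proximal.}

Here is the plan of the paper. Section~2 fixes notation and defines Banach density for actions of
arbitrary groups. In Section~3 we show that an algebra of sets on which all invariant means agree
can be enlarged to one with a uniquely ergodic Stone space. In Section~4 we characterize the actions
with a uniquely ergodic model (Theorem~\ref{thm:ue}). There Rokhlin towers are replaced by Ekeland's
variational principle and by minimal cuts. In Section~5 we make the model minimal and proximal
(Theorem~\ref{thm:se}). In Section~6 we show that the Jewett--Krieger theorem holds for Kazhdan groups
and for their products with $\mZ$, and fails for every group that maps onto a non-abelian free group.
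We also show that the equivalence of Li and Tu holds for $G$ only if $G$ has no ICC quotient, and
that for such groups proximality and unique ergodicity do force all pairs to be Banach proximal.

\section{Preliminaries}
This section collects the basic notions and two lemmas that are used throughout.
We fix finite sets $G_1\subset G_2\subset\dotsb$ with union $G$.

\subsection{Topological dynamics}
A $G$-system is \emph{minimal} if all its orbits are dense, and \emph{uniquely ergodic} if it has
exactly one invariant probability measure. It is \emph{strongly proximal} if the induced system on
probability measures is proximal. We call a pair of points \emph{Banach proximal} if every invariant
measure on its orbit closure is carried by the diagonal. For a single map this is one of the
equivalent conditions in \cite[Proposition~4.1]{LT}.

\subsection{Actions and colorings}
Sets and functions on $X$ are taken modulo null sets. An action is \emph{free} if almost every
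stabilizer is trivial. If $\A$ is a countable invariant algebra that is dense in the measure algebra,
then its Stone space, with the measure induced by $\mu$, is a model.

A \emph{coloring} is a measurable map $Q:X\to A$, where the alphabet $A$ is finite unless we say
otherwise. For $F\subset G$ put $Q^F(x)=(Q(gx))_{g\in F}$. We call $Q^G(x)$ the \emph{name} of $x$.
The name map is equivariant for the shift $(hy)_g=y_{gh}$ on $A^G$. A pattern $w\in A^F$
\emph{occurs in $y$ at $h$} if $(hy)|_F=w$.

\subsection{Invariant means and Banach density}
A \emph{mean} is a positive linear functional $m$ on the real space $L^\infty(X,\mu)$ with $m(1)=1$.
Let $\M$ be the set of $G$-invariant means; it contains $\mu$. We identify sets with their indicator
functions and define the \emph{upper Banach density} by
\[BD^*(f)=\max_{m\in\M}m(f).\]
For an ergodic transformation, $BD^*(E)$ is the usual upper Banach density of the set of times at
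which a typical orbit visits $E$.

If $Q$ is a coloring with a compact metric alphabet and $m\in\M$, then $f\mapsto m(f\circ Q^G)$,
$f\in C(A^G)$, is an invariant probability measure on $A^G$. We call it the \emph{law} of $Q$ under
$m$ and denote it by $Q_*m$. Spaces of measures carry the weak$^*$ topology.

\begin{defn}\label{def:wh}
An action is \emph{weakly homogeneous} if for every $m\in\M$ and every coloring $P:X\to A$, the law
$P_*\mu$ lies in the closure of $\{Q_*m:\ Q:X\to A\}$.
\end{defn}

In the language of~\cite{Ke}, the action is weakly contained in the action defined by each
invariant mean.

A \emph{flow} is a family $\phi=(\phi_g)_{g\in F}$ of functions in $L^\infty$, with $F\subset G$
finite. We think of $\phi_g(x)$ as mass sent from $x$ to $gx$. Put
\[\dv\phi=\sum_{g\in F}(\phi_g-\phi_g\circ g^{-1}),\qquad \nabla_g v=v-v\circ g.\]
For $m\in\M$ and $v\in L^\infty$ we have $m(v\dv\phi)=\sum_g m(\phi_g\nabla_gv)$.

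\begin{lem}\label{lem:BD}
Let $f\in L^\infty$.
\begin{enumerate}
\item If $BD^*(f)<a$, then $f\le a+\dv\phi$ for a flow $\phi$ consisting of simple functions.
\item Suppose that $\int_Ef\,d\mu\le c\sum_{g\in F}\mu(E\triangle gE)$ for all measurable $E$,
where $c$ is a constant and $F$ is finite. Then $BD^*(f)\le0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The functional $p(f)=\inf_\phi\operatorname{ess\,sup}(f-\dv\phi)$ is finite and sublinear, and
every linear functional below $p$ is an invariant mean. So $p(f)\le BD^*(f)$ by the Hahn--Banach
theorem. It remains to approximate a flow uniformly by simple functions.

(2) By Day's convexity argument~\cite{D}, each $m\in\M$ is the weak$^*$ limit of a net of probability
densities $p_i$ with $\|p_i\circ g-p_i\|_1\to0$ for all $g$. Integrating the hypothesis over the level
sets of $p_i$ gives $\int fp_i\,d\mu\le c\sum_{g\in F}\|p_i\circ g-p_i\|_1$. Hence $m(f)\le 0$.
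\end{proof}

\begin{lem}\label{lem:test}
Let $P:X\to A$ be a coloring of an ergodic action and $\U$ a neighborhood of $P_*\mu$.
There is $\ep>0$ with the following property. For every $\eta>0$ there is a function
$\Delta:A^G\to[0,2]$ of finitely many coordinates such that $\int\Delta\,dP_*\mu<\ep\eta$ and every
invariant measure $\lambda$ with $\int\Delta\,d\lambda\le4\ep$ lies in $\U$.
\end{lem}
\begin{proof}
Choose $\ep$ and a finite $N\subset G$ such that $\U$ contains all $\lambda$ with
$\sum_{w\in A^N}|\lambda[w]-P_*\mu[w]|\le4\ep$, where $[w]$ is the cylinder of $w$. Put
\[\Delta(y)=\sum_{w\in A^N}\Bigl|\sum_gp(g)1_{[w]}(gy)-P_*\mu[w]\Bigr|,\]
where $p$ is a finitely supported probability on $G$. The second property follows from the triangle
inequality. By the mean ergodic theorem, the mean of a vector-valued $L^2$ function lies in the closed
convex hull of its translates. So the first property holds for a suitable $p$.
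\end{proof}

\section{Uniform algebras}
An invariant algebra $\A$ of measurable sets is called \emph{uniform} if $m(E)=\mu(E)$ for all $E\in\A$
and $m\in\M$. For one transformation this notion goes back to~\cite{HR}. When $G$ is not amenable, an
invariant measure on the Stone space of $\A$ need not extend to an invariant mean, so that space need
not be uniquely ergodic. In this section we remove this difficulty.

Let $\A$ be uniform. Denote by $\mathcal{L}(\A)$ the closure in $L^\infty$ of the $\A$-simple functions
for the seminorm $BD^*(|f|)$, and put $\overline{\A}=\{E:\ 1_E\in\mathcal{L}(\A)\}$. All invariant means
agree with $\mu$ on $\mathcal{L}(\A)$. A Lipschitz function of finitely many members of
$\mathcal{L}(\A)$ is again a member. Hence $\overline{\A}$ is a uniform algebra.

If $f\in\mathcal{L}(\A)$ and $\mu(f=s)=0$, then $\{f>s\}\in\overline{\A}$, as one sees by squeezing its
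indicator between two Lipschitz functions of $f$. So every member of $\mathcal{L}(\A)$ is a uniform
limit of $\overline{\A}$-simple functions.

\begin{lem}\label{lem:sand}
Let $\A$ be uniform and let $f\in\mathcal{L}(\A)$ satisfy $\mu(f)<0$. Then $f\le\dv\phi$ for a flow
$\phi$ whose members lie in $\mathcal{L}(\A)$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:BD}, after rescaling $f$, we have $f\le-\ep+\dv\theta$ for some $\ep>0$ and a flow
$(\theta_g)_{g\in F}$ with $|\theta_g|\le1$. We use a nonlinear form of the divisible
sandpile~\cite{LP}. Let $\sigma(s)=\max(-1,\min(1,s))$ and $v_0=0$, and define
\[\phi^n_g=\sigma(\nabla_gv_n),\qquad r_n=f-\dv\phi^n,\qquad v_{n+1}=v_n+\frac{r_n^+}{2|F|}.\]
All these functions lie in $\mathcal{L}(\A)$.

Raising $v_n(x)$ by $s$ raises $\dv\phi^n(x)$ by at most $2|F|s$, and raising $v_n$ at other points does
not raise it. Hence $r_{n+1}\ge r_n-r_n^+$, and so $r_n\ge0$ wherever $v_n>0$. Therefore
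\[0\le\mu(v_nr_n)\le-\ep\mu(v_n)+\sum_{g\in F}\mu\bigl((\theta_g-\phi^n_g)\nabla_gv_n\bigr)
\le-\ep\mu(v_n)+|F|.\]
Thus $v_n$ increases to an integrable function $v$, and $r_n^+\to0$ almost everywhere and in $L^1$.
With $\phi_g=\sigma(\nabla_gv)$ we get $f\le\dv\phi$, with equality on $\{v>0\}$.

It remains to show that $\phi_g\in\mathcal{L}(\A)$. Fix $m\in\M$ and $R>0$, and let $\psi=\min(v,R)$.
Then $\psi(f-\dv\phi)=0$. Also $(\theta_g-\phi_g)\nabla_g\psi\le1$, since this product is non-positive
where $|\nabla_gv|\ge1$. As above we get $\ep\, m(\psi)\le|F|$, so $m(v>R)\le|F|/(\ep R)$.

Now let $\psi_n=\min(v-v_n,R)$. On $\{\psi_n>0\}$ we have $\dv(\phi-\phi^n)=r_n$. Hence
\[\sum_{g\in F}m\bigl((\phi_g-\phi_g^n)\nabla_g\psi_n\bigr)\le R\,m(r_n^+)=R\,\mu(r_n^+).\]
Since $\sigma$ is non-decreasing and $1$-Lipschitz, each product on the left is non-negative, and it is
at least $(\phi_g-\phi^n_g)^2$ at the points $x$ with $v(x),v(gx)\le R$. It follows that
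\[m\bigl((\phi_g-\phi_g^n)^2\bigr)\le R\,\mu(r_n^+)+\frac{8|F|}{\ep R}.\]
The bound does not depend on $m$. Let $n\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{prop}\label{prop:uniform}
Let $\A$ be uniform. Every countable subset of $\overline{\A}$ is contained in a countable invariant
algebra whose Stone space is uniquely ergodic.
\end{prop}
\begin{proof}
Let $E\in\overline{\A}$ and $a>\mu(E)$. By Lemma~\ref{lem:sand} and uniform approximation,
$1_E\le a+\dv\phi$ for an $\overline{\A}$-simple flow $\phi$. Closing up countably many times, we get a
countable invariant algebra $\A'$ that contains the given subset and has such an $\A'$-simple flow for
every $E\in\A'$ and every rational $a>\mu(E)$. An invariant measure $\lambda$ on its Stone space then
satisfies $\lambda(E)\le\mu(E)$ for all $E\in\A'$. So $\lambda=\mu$.
\end{proof}

\section{Uniquely ergodic models}
In this section we prove the following characterization. Freeness is not needed.

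\begin{thm}\label{thm:ue}
For an ergodic action of $G$ the following are equivalent:
\begin{enumerate}
\item it has a uniquely ergodic model;
\item it is weakly homogeneous;
\item it has a countable dense uniform algebra.
\end{enumerate}
\end{thm}

The proof needs some preparation. We first make a single coloring nearly uniform. Given a coloring
$R:X\to B$ and a finite set $F$, the \emph{defect set} $\Def(O)$ of a coloring $O:X\to B$ is the set of
$x$ such that $R^F$ takes the value $O^F(x)$ with probability zero.

\begin{prop}\label{prop:one}
Let $P:X\to A$ be a coloring of a weakly homogeneous ergodic action, $\U$ a neighborhood of $P_*\mu$,
and $0<\eta<1$. There are a coloring $R:X\to B$, a map $\pi:B\to A$, a finite symmetric set $F\ni e$ and
$\tau>0$ such that $\mu(\pi R\ne P)<\eta$, and
\[(\pi O)_*m\in\U\quad\text{whenever } O:X\to B,\ m\in\M \text{ and } m(\Def(O))\le\tau.\]
\end{prop}
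\begin{proof}
Take $\ep$ and $\Delta$ from Lemma~\ref{lem:test}, and let $\Delta$ depend on the coordinates in
$F_0\ni e$. Write $\Delta_Q=\Delta\circ Q^G$. The colorings $X\to A$ form a complete space for the metric
$\mu(Q\ne Q')$, and $Q\mapsto\mu(\Delta_Q)$ is continuous and non-negative. Ekeland's variational
principle~\cite{Ek} gives a coloring $Q$ with
\[\mu(\Delta_Q)+\ep\mu(Q\ne P)\le\mu(\Delta_P)\quad\text{and}\quad
\mu(\Delta_Q)\le\mu(\Delta_{Q''})+\ep\mu(Q\ne Q'')\ \text{ for all }Q''.\]
The first inequality gives $\mu(Q\ne P)<\eta$.

Let $m\in\M$. By weak homogeneity there is $Q'$ with $m(\Delta_{Q'})<\ep$. For a measurable set $E$,
apply the second inequality to the coloring equal to $Q'$ on $E$ and to $Q$ elsewhere. This gives
\[\int_E(\Delta_Q-\Delta_{Q'}-\ep)\,d\mu\le2\sum_{g\in F_0}\mu(E\triangle gE).\]
By Lemma~\ref{lem:BD}(2), $m(\Delta_Q)\le2\ep$. As $m$ was arbitrary, Lemma~\ref{lem:BD}(1) gives a simple
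flow $\phi$ with $\Delta_Q\le3\ep+\dv\phi$.

Let $R=(Q,\phi)$ and let $\pi$ be the first projection. Choose $F$ so large that the last inequality at $x$
involves only $R^F(x)$. For any $O=(\pi O,\phi')$ we then have
$\Delta_{\pi O}\le3\ep+\dv\phi'+c1_{\Def(O)}$, with $c$ independent of $O$. So $\tau=\ep/c$ works.
\end{proof}

Upper Banach density is not continuous under convergence in measure, so we cannot simply iterate
Proposition~\ref{prop:one}. We shall instead patch infinitely many colorings along minimal cuts.

Fix a finite symmetric set $F$. A \emph{flow on} $H\subset X$ is a flow $(\phi_g)_{g\in F}$ with
$0\le\phi_g\le1$ and $\phi_g(x)=0$ unless $x,gx\in H$. Its \emph{net flow} from $x$ to $gx$ is
$\phi_g(x)-\phi_{g^{-1}}(gx)\in[-1,1]$. These numbers add up to $\dv\phi(x)$. For $m\in\M$, the number
$m(1_E\dv\phi)$ is the mean of the net flow from $E$ to its complement.

\begin{defn}
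Let $H,Z\subset X$ and $t>0$. A set $H'\subset H$ is a \emph{$t$-cut of $(H,Z)$} if there is a flow $\phi$
on $H$ such that
\begin{enumerate}
\item $1_Z-\dv\phi\ge t$ on $H'$, and $1_Z-\dv\phi\le t$ on $H\setminus H'$;
\item the net flow from $x$ to $gx$ equals $1$ whenever $g\in F$, $x\in H'$ and $gx\in H\setminus H'$.
\end{enumerate}
\end{defn}

The next lemma is a measurable version of the known relation between minimal cuts and total variation
minimization (see~\cite{C}).

\begin{lem}\label{lem:cut}
Let $H,Z$ be measurable sets in any action. There is a function $u$ on $H$, given by a function of the name
of $(1_H,1_Z)$ that depends only on the law of this coloring, such that for every $t>0$:
\begin{enumerate}
\item $\{u>t\}$ is a $t$-cut of $(H,Z)$;
\item every $t$-cut $H'$ satisfies $\{u>t\}\subset H'\subset\{u\ge t\}$.
\end{enumerate}
If $Z$ is empty, then $u=0$.
\end{lem}
\begin{proof}
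Work first in the factor generated by $H$ and $Z$. The flows on $H$ form a weakly compact convex set, so one
of them minimizes $\int_Hu^2d\mu$, where $u=1_Z-\dv\phi$. By minimality, for $x,gx\in H$ we have
$\phi_g(x)=1$ if $u(x)>u(gx)$, and $\phi_g(x)=0$ if $u(x)<u(gx)$. This proves (1) and the last assertion.

For (2) it suffices to show that a $t''$-cut $H''$ is contained in a $t'$-cut $H'$ whenever $t'<t''$.
Let $\phi',\phi''$ be their flows and let $E=H''\setminus H'$. Then
\[(t''-t')\mu(E)\le\int_E\dv(\phi'-\phi'')\,d\mu.\]
An edge from $E$ to $H\setminus E$ ends in $H'$ or in $H\setminus H''$. In the first case the net flow of
$\phi'$ along it is $-1$, and in the second the net flow of $\phi''$ is $1$. So the integral is
non-positive, and $E$ is null.
\end{proof}

The point of the next lemma is that its bound does not depend on the number of pieces.
Defect sets and cuts are taken with the same set $F$.

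\begin{lem}\label{lem:patch}
Let $Q_1,Q_2,\dotsc$ be colorings with alphabet $B$, and let $X=H_0\supset H_1\supset\dotsb$ have null
intersection. Suppose that $H_k$ is a $t_k$-cut of $(H_{k-1},\Def(Q_k))$ with $t_k\le t$. If $O=Q_k$ on
$S_k=H_{k-1}\setminus H_k$ for all $k$, then $BD^*(\Def(O))\le2t$.
\end{lem}
\begin{proof}
Let $\phi^k$ be the flow of the $k$-th cut. Put $\Phi_g(x)=\phi^k_g(x)$ if $x$ and $gx$ lie in the same
$S_k$, and $\Phi_g(x)=0$ otherwise. For $x\in S_k$ put
\[z(x)=1_{\Def(Q_k)}(x),\quad a(x)=\#\{g\in F:gx\in H_k\},\quad a'(x)=\#\{g\in F:gx\notin H_{k-1}\}.\]
On $S_k$ we have $\dv\phi^k=\dv\Phi-a$. Hence $z+a\le t+\dv\Phi$ on $X$, and $m(z+a)\le t$ for every
$m\in\M$. The functions $a$ and $a'$ count the same edges from opposite ends, so $m(a')=m(a)$.
Finally, $1_{\Def(O)}\le z+a+a'$.
\end{proof}

We now set up the construction. Let $(E_i)$ be a dense sequence in the measure algebra in which every term
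is repeated infinitely often. We shall choose data $(R_i,B_i,\pi_i,F_i,\tau_i)$ by applying
Proposition~\ref{prop:one} to the coloring
\[P_i=(1_{E_i},R_1,\dotsc,R_{i-1}):X\to A_i=\{0,1\}\times B_1\times\dotsb\times B_{i-1}.\]
Write $\Def_j$ for the defect set relative to $R_j$ and $F_j$.

Suppose that the data have been chosen for all $j<i$. An \emph{$i$-scheme} consists of
\begin{itemize}
\item an \emph{input} $W:X\to A_i$ and colorings $O_j:X\to B_j$ for $j<i$;
\item sets $X=H_{j,j}\supset H_{j,j+1}\supset\dotsb\supset H_{j,i}$ for $j<i$;
\item \emph{thresholds} $t_{j,k}\in[\tau_j/4,\tau_j/2]$ for $j<k\le i$.
\end{itemize}
Let $O_{k,j}$ denote the $B_j$-component of $\pi_kO_k$ if $k<i$, and of $W$ if $k=i$. We require, for
$j<k\le i$ and with cuts relative to $F_j$, that
\begin{equation}\label{eq:scheme}
\begin{gathered}
H_{j,k}\text{ is a }t_{j,k}\text{-cut of }(H_{j,k-1},\Def_j(O_{k,j})),\\
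O_j=O_{k,j}\ \text{ on } H_{j,k-1}\setminus H_{j,k}.
\end{gathered}
\end{equation}
Nothing is required of $O_j$ on $H_{j,i}$. For $l<i$, an $i$-scheme restricts to an $l$-scheme with input
$\pi_lO_l$. We also regard a scheme as a single coloring, made of the input, the $O_j$ and the $H_{j,k}$.

An $i$-scheme is \emph{regular} if its input is $P_i$ and, for each of its cuts, the function $u$ of
Lemma~\ref{lem:cut} equals the threshold only on a null set. In such a scheme $H_{j,i}$ is empty, because
$\Def_j(R_j)$ is. Regular schemes are built by taking $j=i-1,\dotsc,1$ and, for each $j$, taking
$k=j+1,\dotsc,i$. At each step the threshold only has to avoid a countable set.

\begin{lem}\label{lem:cont}
Let $\Sc$ be a regular $i$-scheme, and let $\Sc^n$ be $i$-schemes with inputs $W^n$ whose thresholds converge
to those of $\Sc$.
\begin{enumerate}
\item If $m_n\in\M$ and $W^n_*m_n\to(P_i)_*\mu$, then $\Sc^n_*m_n\to\Sc_*\mu$.
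\item If $\mu(W^n\ne P_i)\to0$, then $\mu(\Sc^n\ne\Sc)\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
Adjoin to $\Sc^n$ its thresholds and the flows of its cuts. This gives colorings with a fixed compact alphabet.
Let $\lambda$ be a limit point of their laws under $m_n$. The conditions~\eqref{eq:scheme} are closed
conditions on names. So the coordinate process of $\lambda$ is an $i$-scheme on the shift space with the
measure $\lambda$. It has the thresholds of $\Sc$, and its input has the law $(P_i)_*\mu$.

Go through its cuts in the order used above. By Lemma~\ref{lem:cut} and regularity, each cut is almost surely
the same function of the name of the input as it is in $\Sc$. In particular each $H_{j,i}$ is null, so the same
holds for each $O_j$. This proves (1).

For (2), take $m_n=\mu$ and adjoin $\Sc$ as a further coordinate. Under any limit law the two schemes have equal
inputs, and hence they are equal.
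\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ue}]
(1) $\Rightarrow$ (2) Identify $X$ with the model. Every $m\in\M$ agrees with $\mu$ on continuous functions, and
hence on sets with null boundary. Any coloring $P$ can be approximated in measure by colorings $Q$ whose color
classes have null boundary, and for these $Q_*m=Q_*\mu$.

(2) $\Rightarrow$ (3) Suppose that we have the data for $j<i$ and a regular $i$-scheme $\Sc_i$; the scheme $\Sc_1$
is just $P_1$. By Lemma~\ref{lem:cont} there are $\eta_i>0$ and a neighborhood $\U_i$ of $(P_i)_*\mu$ such that
the following hold for every $i$-scheme $\Sc$, with input $W$, whose thresholds are within $\eta_i$ of those of
$\Sc_i$:
\begin{enumerate}
\item[(a)] if $m\in\M$ and $W_*m\in\U_i$, then the marginals of $\Sc_*m$ and $(\Sc_i)_*\mu$ on $G_i$ are within
$1/i$ in total variation;
\item[(b)] if $\mu(W\ne P_i)<\eta_i$, then $\mu(\Sc\ne\Sc_i)<2^{-i}$.
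\end{enumerate}
We may assume that $\eta_i<\eta_{i-1}/2$, where $\eta_0=1$. Apply Proposition~\ref{prop:one} to $P_i$, $\U_i$ and
$\eta_i$ to get the $i$-th data. Choose a regular $(i+1)$-scheme $\Sc_{i+1}$ whose thresholds $t_{j,k}$, $k\le i$,
are within $\eta_i/2$ of those of $\Sc_i$. In $\Sc_{i+1}$ we have $O_i=R_i$. So its restriction to an $i$-scheme
has input $\pi_iR_i$, and by (b) it differs from $\Sc_i$ on a set of measure less than $2^{-i}$.

Thus each $O_j$ and each $H_{j,k}$ converges almost everywhere as $i\to\infty$, and each $t_{j,k}$ converges.
From now on these symbols denote the limits. Taking weak$^*$ limits of the flows shows that \eqref{eq:scheme}
holds for all $j<k$. Hence for every $i$ the limits form an $i$-scheme with input $\pi_iO_i$, and its thresholds
are within $\eta_i$ of those of $\Sc_i$.

The set $H_{j,i}$ is empty in $\Sc_i$, so its limit has measure at most $2^{1-i}$. Lemma~\ref{lem:patch} now gives
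$BD^*(\Def_j(O_j))\le\tau_j$ for every $j$. Therefore $(\pi_iO_i)_*m\in\U_i$ for all $i$ and all $m\in\M$.
By (a), the laws of $(O_1,\dotsc,O_{i-1})$ under any two invariant means are within $2/i$ on $G_i$. So the
invariant algebra generated by all the $O_j$ is uniform. It is dense, because the first component of $\pi_iO_i$
differs from $1_{E_i}$ on a set of measure at most $\eta_i+2^{-i}$.

(3) $\Rightarrow$ (1) This is a consequence of Proposition~\ref{prop:uniform}.
\end{proof}

\section{Minimal and proximal models}
For a non-amenable group, the support of the measure in a uniquely ergodic system need not be minimal.
For free actions we can nevertheless improve the model.

\begin{thm}\label{thm:se}
For a free ergodic action of $G$ the following are equivalent:
\begin{enumerate}
\item it is weakly homogeneous;
\item it has a strictly ergodic model.
\end{enumerate}
If $G$ is ICC, they are also equivalent to:
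\begin{enumerate}
\item[(3)] it has a strictly ergodic proximal model.
\end{enumerate}
If $G$ is amenable, then (1) always holds.
\end{thm}

Until the end of this section the action is free and ergodic. If $G$ is amenable, let $\B$ be the algebra of all
measurable sets. Otherwise we assume weak homogeneity, take a dense uniform algebra $\A$ from
Theorem~\ref{thm:ue}, and let $\B=\overline{\A}$.

Let $K\ni e$ be finite and symmetric. A subset of $X$ or of $G$ is \emph{$K$-separated} if it contains no two
distinct points $x,x'$ with $x'\in Kx$. There is a finite partition of $X$ into $K$-separated sets from $\B$.
Indeed, by freeness and density, $X$ is covered by a sequence of $K$-separated sets $U_n$, which in the
non-amenable case can be taken in $\A$. Color these sets greedily, one after another, with $|K|$ colors. In the
non-amenable case the result is $\A$-measurable on $U_1\cup\dotsb\cup U_n$, whose complement lies in $\A$ and has
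small measure. So the color classes lie in $\overline{\A}$. By going through the classes one at a time, we also
see that every set in $\B$ has a maximal $K$-separated subset in $\B$.

\begin{defn}
Let $Y\subset A^G$ be a subshift. A \emph{$Y$-coloring} is a $\B$-measurable coloring whose names lie in $Y$.
We call $Y$ \emph{flexible} if there is a finite symmetric set $L\ni e$ with the following property. For every
$\B$-measurable $Q:X\to A$ there is a $Y$-coloring $Q'$ such that $Q'(x)=Q(x)$ whenever $Q^L(x)$ is a pattern of
$Y$. Passing from $Q$ to $Q'$ is called a \emph{repair}.
\end{defn}

Full shifts are flexible, and so are products of two flexible subshifts. If $Y$ is flexible, $y^1,\dotsc,y^k\in Y$,
and the finite sets $LW_1,\dotsc,LW_k$ are disjoint, then some $Y$-coloring has a positive measure set of names
that agree with $y^i$ on $W_i$ for all $i$. To get it, take a sufficiently separated set $M\in\B$ of positive
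measure, write $y^i_g$ on $gM$ for $g\in LW_i$, and repair. We call this \emph{gluing}.

The next lemma is essentially the probabilistic argument of~\cite{FTV}.

\begin{lem}\label{lem:icc}
Let $G$ be ICC and let $D\ni e$ be finite and symmetric. There are $D$-separated sets $\Lambda,S\subset G$, with
$\Lambda$ finite and non-empty, such that for all $g,g'\in\Lambda^{-1}D\Lambda$ some $\lambda\in\Lambda$ satisfies
$\lambda g,\lambda g'\in S$.
\end{lem}
\begin{proof}
Let $\Omega$ consist of $D$ and of all elements that conjugate some member of $D\setminus\{e\}$ into $D$.
It is symmetric, and it is a finite union of cosets of subgroups of infinite index. Finitely many such cosets
cannot cover a group~\cite{N}. So for every $n$ there is a set $\Lambda$ of size $n$ with
$\lambda'\lambda^{-1}\notin\Omega$ for distinct $\lambda,\lambda'\in\Lambda$. For $g\ne g'$, at most one
$\lambda\in\Lambda$ then satisfies $\lambda g'\in D\lambda g$.

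Give the elements of $G$ independent uniform labels in $[0,1]$, and let $S$ be the set of $s$ with the largest label
in $Ds$. This set is $D$-separated. Fix $g,g'$. For all but at most one $\lambda$, the event
$\lambda g,\lambda g'\in S$ has probability at least $p=(2|D|)^{-2}$. It depends on the labels in
$D\lambda g\cup D\lambda g'$, and each of these sets meets at most $4|D|^2$ of them. So at least $p(n-1)$ of the
events are independent. The conclusion fails with probability at most $|D|^2n^4(1-p)^{p(n-1)}$, which is less than
$1$ for large $n$.
\end{proof}

As in \cite{W12,FTV,GTWZ}, we obtain minimality and proximality by inserting one pattern at a sparse set of places.

\begin{lem}\label{lem:stamp}
Let $Y$ be flexible, $P$ a $Y$-coloring, $N,J\subset G$ finite and $\eta>0$. There are a flexible $Y'\subset Y$,
a $Y'$-coloring $P'$, a finite $W\subset G$ and $M\in\B$ such that
\begin{enumerate}
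\item every pattern of $Y$ on $N$ occurs in every point of $Y'$;
\item $P'=P$ off $WM$, $\mu(WM)<\eta$, and the sets $JWx$, $x\in M$, are pairwise disjoint;
\item if $G$ is ICC, then $Y'$ has a pattern $p$ such that any two points of $Y'$, one of which contains $p$,
agree on some set $Nh$.
\end{enumerate}
\end{lem}
\begin{proof}
By gluing, there are $z\in Y$ and a finite $V\supset N\cup\{e\}$ such that the pattern $w=z|_V$ contains all patterns
of $Y$ on $N$. Put $U=L^2V$. Enlarge $J$ so that $e\in J$ and $|U|<\eta|JU|$, and put $D=(JU)^{-1}JU$.
If $G$ is ICC, take $\Lambda$ and $S$ from Lemma~\ref{lem:icc}. Otherwise let $\Lambda=\{e\}$ and $S=G$. Put
\[K=\Lambda^{-1}D\Lambda,\qquad W=U\Lambda,\qquad \Lambda_g=\{\lambda\in\Lambda:\ \lambda g\in S\}\quad(g\in K).\]
Any two of the sets $\Lambda_g$ intersect.

Call a position $x$, in a configuration or in a colored orbit, \emph{marked} if there is $g\in K$ such that $w$ occurs
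at $\lambda x$ for all $\lambda\in\Lambda_g$. Let $Y'$ be the set of $y\in Y$ in which every set $Kh$ contains a marked
position. Then (1) holds.

To show that $Y'$ is flexible, take a coloring and first repair it into $Y$. Let $M$ be a maximal $K$-separated subset of
\[\{x:\ Kx\text{ contains no marked point}\}.\]
The set $\Lambda M$ is $D$-separated. Write $z_g$ on $g\Lambda M$ for $g\in LV$, and repair into $Y$ again.
These two operations change nothing off $WM$, and they make every point of $M$ marked. If $x$ was marked before,
then $x\notin KM$, so the colors on $V\Lambda x$ are unchanged. By the maximality of $M$, the result is a $Y'$-coloring.
If the original coloring agrees with a point of $Y'$ on a large enough fixed neighborhood of $x$, then no step changes
the color of $x$. So $Y'$ is flexible.

Let $P'$ be the result of this procedure applied to $P$. The sets $gM$, $g\in JW$, are pairwise disjoint, and
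$|JW|=|JU||\Lambda|$. Hence $\mu(WM)\le|U|/|JU|$, and (2) holds.

Let $G$ be ICC. By gluing there is a $Y$-coloring for which, on a positive measure set of $x$, the pattern $w$ occurs at
$sx$ for all $s\in S\cap\Lambda K$. All points of $Kx$ are then marked, so the above procedure leaves $V\Lambda Kx$
unchanged. Thus $Y'$ has a pattern $p$ in which $w$ occurs at every $s\in S\cap\Lambda K$.

Suppose that $p$ occurs in $y$ at $h$, and let $y'\in Y'$. Some $gh$ with $g\in K$ is marked in $y'$, say by means of
$\Lambda_{g'}$. For $\lambda\in\Lambda_g\cap\Lambda_{g'}$, the pattern $w$ occurs at $\lambda gh$ in both $y$ and $y'$.
This proves (3).
\end{proof}

For amenable groups, near uniqueness of the invariant measure is compatible with flexibility. We use the quasi-tilings of
Ornstein and Weiss~\cite{OW}, described by local conditions as in~\cite{FT}.

\begin{lem}\label{lem:tile}
Let $G$ be amenable, $Y$ flexible, $P$ a $Y$-coloring, $\U$ a neighborhood of $P_*\mu$ and $0<\eta<1$. There are a finite
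alphabet $C$, a flexible $Y'\subset Y\times C^G$ all of whose invariant measures project into $\U$, and a $Y'$-coloring whose
first component differs from $P$ on a set of measure at most $2\eta$.
\end{lem}
\begin{proof}
Take $\ep$ and $\Delta$ from Lemma~\ref{lem:test}, and let $\Delta$ depend on the coordinates in $F\ni e$.
For $S\subset G$ put $S^\circ=\{s:\ LFs\subset S\}$. Choose a small $\delta<\min(\ep/6,1/4)$, an integer $r>\delta^{-2}$ and
F\o lner sets $T_1,\dotsc,T_r$ with $|T_i^{-1}T_j|\le(1+\delta)|T_j|$ for $i<j$. A \emph{shape of rank $i$} is a set
$S\subset T_i$ with $|S|\ge(1-\delta)|T_i|$. We make the choices so that every shape satisfies $|S^\circ|\ge(1-\ep)|S|$ and
$|LS|\le2|S|$.

A symbol of $C$ at a position $x$ lists at most one shape $S$ of each rank, and each such $Sx$ is called a \emph{tile}.
The tile is \emph{good} if the sum of $\Delta$ over the positions in $S^\circ x$ is at most $\ep|S|$.
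Let $Y'\subset Y\times C^G$ be defined by these conditions:
\begin{enumerate}
\item[(i)] the tiles are pairwise disjoint;
\item[(ii)] for all $i$ and $x$, more than $\delta|T_i|$ points of $T_ix$ lie in tiles of rank at least $i$;
\item[(iii)] all tiles are good.
\end{enumerate}

Given a coloring, repair its first component into $Y$ and delete all tiles that meet another tile. Next, for $i=r,\dotsc,1$,
go through the classes of a partition into $T_i^{-1}T_i$-separated sets from $\B$. At each $x$ where (ii) fails for $i$, add
as a tile of rank $i$ the part of $T_ix$ not covered by tiles of rank at least $i$, and delete the tiles of lower rank that it
meets. Now (i) and (ii) hold. Overwrite each tile that is not good by a good pattern of $Y$; one exists since
$\int\Delta\,dP_*\mu<\ep$. Finally, repair the first component again. This does not change the sets $FS^\circ x$, so (iii) holds.

Where the input agrees with a point of $Y'$ on a large enough fixed neighborhood, no step changes anything. So $Y'$ is flexible.
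Apply the procedure to $P$, with no tiles at the start. The tiles that are overwritten cover measure at most $\eta$, so $P$
changes on a set of measure at most $2\eta$.

Let $\lambda$ be an invariant measure on $Y'$, and let $a_i$ be the probability that $e$ lies in a tile of rank at least $i$.
The probability that $T_i$ meets a tile of higher rank is at most $a_{i+1}(1+\delta)/(1-\delta)$. By (ii),
\[a_i-a_{i+1}\ge\delta\Bigl(1-\frac{1+\delta}{1-\delta}\,a_{i+1}\Bigr).\]
If $a_1<1-3\delta$, then all $r$ differences are at least $\delta^2$, which is impossible. So $a_1\ge1-3\delta$, and
$\int\Delta\,d\lambda\le\ep+2(3\delta+\ep)\le4\ep$.
\end{proof}

If $G$ is not amenable, we fix finite symmetric sets $e\in L_1\subset L_2\subset\dotsb$ such that $|L_qE|\ge q|E|$ for every
finite $E\subset G$. They exist by F\o lner's criterion.

\begin{prop}\label{prop:base}
The action has a minimal model $Y$, which is proximal if $G$ is ICC, given by a sequence $b=(b_1,b_2,\dotsc)$ of
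$\B$-measurable colorings. If $G$ is amenable, then $Y$ can be taken uniquely ergodic.
\end{prop}
\begin{proof}
Let $(E_k)$ be a dense sequence in $\B$ with every term repeated infinitely often. Start from the trivial subshift and coloring.
In round $k$ perform the following steps.
\begin{itemize}
\item Multiply the subshift by $\{0,1\}^G$ and adjoin $1_{E_k}$ to the coloring.
\item Apply Lemma~\ref{lem:stamp} with $N=G_k$.
\item If $G$ is ICC, apply it again, with $N$ the domain of the pattern $p$ just obtained.
\item If $G$ is amenable, apply Lemma~\ref{lem:tile} with a neighborhood whose members have marginals on $G_k$ within $1/k$ of
each other.
\end{itemize}
Number all steps consecutively, and let the $n$-th step change the existing coordinates only on a set $C_n$ of measure less than
$2^{-n}$. Then each coordinate converges almost everywhere. The limit $b$ generates the measure algebra, and its names lie in
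the inverse limit $Y$ of the subshifts.

Every pattern of $Y$ occurs in every point of $Y$, so $Y$ is minimal. If $G$ is ICC, then for every $k$ any two points agree in
the first $k$ coordinates on some set $G_kh$, so $Y$ is proximal. If $G$ is amenable, then $Y$ is uniquely ergodic and we are done.

Suppose that $G$ is not amenable. We must arrange that $b_i$ is $\overline{\A}$-measurable, and it suffices to get
$BD^*(\bigcup_{n\ge q}C_n)\le1/q$ for all $q$. Here $C_n=W_nM_n$ as in Lemma~\ref{lem:stamp}(2), or $C_n$ is empty, and we are
free to choose $J=J_n$. Join $x$ to $x'$ if $x'\in L_q^2x$, and consider the components of $C_q\cup\dotsb\cup C_n$ in this graph.

We claim that there can be found finite sets $K_n\ni e$ such that, for all $q\le n$, the component of each point $x$ lies in $K_nx$.
Given $K_{n-1}$, choose $J_n\supset L_n^2K_{n-1}L_n^2$. Two consecutive visits of a path to $C_n$ differ by an element of $J_n$,
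so they lie in the same block $W_nx$. Hence every component is an old component or lies in a single set $J_nW_nx$.
This proves the claim.

The components are finite, and their images under multiplication by $L_q$ are disjoint. So $\mu(L_qE)\ge q\mu(E)$ for every measurable
$E\subset C_q\cup\dotsb\cup C_n$, and hence for every measurable subset of $C=\bigcup_{n\ge q}C_n$. For an arbitrary measurable $E$ we get
\[q\mu(C\cap E)\le\mu(L_qE)\le\mu(E)+\sum_{g\in L_q}\mu(E\triangle gE).\]
By Lemma~\ref{lem:BD}(2), $BD^*(C)\le1/q$.
\end{proof}

In the non-amenable case it remains to recover unique ergodicity. We adapt the almost one-to-one extensions of Furstenberg and
Weiss~\cite{FW}, adding coordinates which force the seams of the construction to be small for every invariant measure.

\begin{prop}\label{prop:fw}
If $G$ is not amenable, then the model $Y$ of Proposition~\ref{prop:base} is a factor of a strictly ergodic model $Y^*$ in which some
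fiber is a single point.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:uniform} we may assume that $X$ is a uniquely ergodic zero-dimensional $G$-system, that $\mu$ has full support,
and that $b$ is continuous. Choose $x_0\in X$ with dense orbit whose image $y_0\in Y$ has trivial stabilizer. Let
$f^0=(f^0_1,f_2^0,\dotsc)$ list the indicators of the clopen subsets of $X$, each infinitely often.

We construct continuous sequences $f^n$ and $c^n$. Only finitely many coordinates of $f^n$ will differ from those of $f^0$, so the name
map of $(b,f^n)$ is always an embedding. For $j>n$ the coloring $c_j^n$ is the constant symbol $*$. Step $n$ has four parts.

(i) Choose increasing integers $N_n,q_n\ge n$ and increasing finite symmetric sets $F_n\supset G_n\cup\{e\}$ as follows. An
\emph{$n$-pattern} is a pattern on $F_n$ of the first $N_n$ coordinates of $b$ and of $f$. It is \emph{legal} if it occurs in $X$ for
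$(b,f^{n-1})$. We require that every invariant law giving the legal $n$-patterns probability at least $1-1/q_n$ is within $1/n$ of
$(b,f^{n-1})_*\mu$, on $G_n$ and in the first $n$ coordinates. This is possible by compactness and the unique ergodicity of $X$.
Put $K_n=L_{q_n}$.

(ii) Choose a finite $W_n\supset G_n$ with two properties. First, every pattern on $F_n$ of the first $n$ coordinates of
$(b,f^{n-1},c^{n-1})$ that occurs in $X$ occurs at some $gx_0$ with $F_n^2g\subset W_n$. Second, $W_n$ contains or misses each of the sets
\begin{equation}\label{eq:blocks}
\widehat W_kh\qquad(k<n,\ hx_0\in V_k),\qquad\text{where }\widehat W_k=F_kK_k^2F_kW_k.
\end{equation}
By (iii) below, the clusters formed by overlapping sets~\eqref{eq:blocks} are finite. So we get the second property by adding to a finite
set all the clusters that meet it.

(iii) Let $V_n\subset X$ be the preimage of a clopen neighborhood of $y_0$, so small that:
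\begin{itemize}
\item the sets $gV_n$, $g\in\widehat W_n$, are disjoint and have total measure less than $2^{-n}$;
\item on each of them $b_1,\dotsc,b_{N_n}$ and the indicators of all $wV_k$, with $k<n$ and $w\in\widehat W_k$, are constant;
\item the sets $\widehat W_nh$, $hx_0\in V_n$, are so far apart that no earlier cluster meets two of them.
\end{itemize}
The last condition keeps the clusters uniformly bounded, which allows it to be met again at the next step.

(iv) Put $f_i^n(wx)=f_i^{n-1}(wx_0)$ for $x\in V_n$, $w\in W_n$ and $i\le N_n$, and leave all other values unchanged. For $j\le n$ define
the \emph{seam}
\[\Sigma_{j,n}=\{g\in G:\ F_jg\text{ meets both }W_n\text{ and }G\setminus W_n\}\subset F_nW_n.\]
By Hall's marriage theorem there are $\gamma(s,l)\in K_j$, for $s\in\Sigma_{j,n}$ and $1\le l\le q_j$, such that all the products
$\gamma(s,l)s$ are distinct. Let $c_j^n=(\gamma(s,l))_{l\le q_j}$ on $sV_n$ for $s\in\Sigma_{j,n}$, and $c_j^n=c_j^{n-1}$ elsewhere.

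The seams avoid the earlier blocks:
\begin{equation}\label{eq:seam}
\Sigma_{j,n}V_n\cap K_k^2F_kW_kV_k=\emptyset\qquad(j\le k<n).
\end{equation}
Indeed, otherwise (iii) gives $s\in\Sigma_{j,n}$ of the form $s=wh$, with $w\in K_k^2F_kW_k$ and $hx_0\in V_k$. Then
$F_js\subset\widehat W_kh$, contrary to (ii).

Each coordinate of $f^n$ and $c^n$ converges almost everywhere. Let $f$ and $c$ be the limits, and let $Y^*$ be the support of
$(b,f,c)_*\mu$. It is a model that factors onto $Y$. Put
\[\Gamma_j=\{c_j\ne*\}=\bigcup_{n\ge j}\Sigma_{j,n}V_n.\]

\emph{Minimality.} Let $g\in W_k$ and $i\le N_k$. Then $f^n_i=f_i^{k-1}(gx_0)$ on $gV_k$ for all $n\ge k$. This follows by induction: if a
set $wV_n$ with $w\in W_n$ meets $gV_k$, then $wx_0\in gV_k$ by (iii), so step $n$ writes the same value again. By~\eqref{eq:seam} we also
have $c_j=c_j^k$ on $gV_k$ for $j\le k$, and $c_j^k$ comes from a continuous function on $Y$. Hence there is exactly one point
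$y^*\in Y^*$ over $y_0$. Since $Y$ is minimal, $y^*$ belongs to every subsystem of $Y^*$.

A pattern of $Y^*$ has positive measure, so it occurs for $(b,f^{n-1},c^{n-1})$ when $n$ is large. By (ii) it occurs at some $gx_0$ with
$F_n^2g\subset W_n$. The set $F_ng$ misses the seams $\Sigma_{j,n}$. By the previous paragraph the pattern occurs in $y^*$ at $g$.
Thus $y^*$ has dense orbit, and $Y^*$ is minimal.

\emph{Unique ergodicity.} We claim that, for $n\ge j-1$, the $j$-pattern of $(b,f^n)$ at $x$ is legal whenever $c^n_j(x)=*$.
This is clear for $n=j-1$. At step $n\ge j$ the pattern is unchanged if $F_jx$ misses $W_nV_n$. Otherwise $x\in gV_n$ with $F_jg$ meeting
$W_n$, and $F_jg\subset W_n$ because $c_j^n(x)=*$. The pattern is then that of $(b,f^{n-1})$ at $gx_0$, and $c_j^{n-1}(gx_0)=*$ by (iii).
This proves the claim. So in $Y^*$ the $j$-pattern is legal wherever $c_j=*$.

By (iii), (iv) and~\eqref{eq:seam}, the map $(x,l)\mapsto c_j(x)_l\,x$ is injective on $\Gamma_j\times\{1,\dotsc,q_j\}$. This is a local
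condition on the name of $c_j$, so it holds in every point of $Y^*$. Therefore every invariant measure $\lambda$ on $Y^*$ satisfies
\[\lambda(c_j\ne*)\le1/q_j\qquad\text{for all }j.\]
By (i), all invariant measures on $Y^*$ have the same $(b,f)$-marginal. Finally, for $n\ge j$ we have $c_j=c_j^{n-1}$ off $\Gamma_n$, because
$\Sigma_{j,k}\subset\Sigma_{n,k}$ for $k\ge n$. So, off a set of $\lambda$-measure at most $1/q_n$, the coordinate $c_j$ is a fixed continuous
function of the $Y$-coordinate. Hence the marginal determines $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:se}]
Clearly (3) implies (2), and (2) implies (1) by Theorem~\ref{thm:ue}. If $G$ is amenable, Proposition~\ref{prop:base} gives (2), and (3) in the
ICC case, with no further hypothesis.

Let $G$ be non-amenable and assume (1). Proposition~\ref{prop:fw} gives (2). If $G$ is ICC, then $Y$ is minimal and proximal. So for any two
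points of $Y^*$ there are $g_n\in G$ that send both of their images in $Y$ toward $y_0$. Both points are then sent toward $y^*$.
Hence $Y^*$ is proximal.
\end{proof}

\begin{rem}
The ICC hypothesis in (3) cannot be dropped, since an element with a finite conjugacy class acts trivially on every minimal proximal
system~\cite{FTV}.
\end{rem}

\section{Examples and applications}
We first list some weakly homogeneous actions. An action has \emph{spectral gap} if there are a finite $F\subset G$ and $c>0$ such that
\begin{equation}\label{eq:gap}
\|f-\mu(f)\|_2^2\le c\sum_{g\in F}\|f\circ g-f\|_2^2\qquad\text{for all }f\in L^2(\mu).
\end{equation}
This holds for all ergodic actions of a group with Kazhdan's property (T), and for the Bernoulli actions of a non-amenable group.

\begin{thm}\label{thm:yes}
A free ergodic action of $G$ has a strictly ergodic model, which can be taken proximal if $G$ is ICC, in each of the following cases:
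\begin{enumerate}
\item the action has spectral gap, for example if $G$ has property (T);
\item the action is weakly contained in a Bernoulli action;
\item $G=H\times\mZ$, where $H$ has property (T).
\end{enumerate}
\end{thm}
\begin{proof}
By Theorem~\ref{thm:se} it is enough to check weak homogeneity.

(1) Here $\M=\{\mu\}$, as is known from~\cite{R,S}. Indeed, if $\mu(f)=0$, then
\[\int_Ef\,d\mu\le\|f\|_\infty\|1_E-\mu(E)\|_1=2\|f\|_\infty\|1_E-\mu(E)\|_2^2,\]
and we can apply \eqref{eq:gap} and Lemma~\ref{lem:BD}(2).

(2) Let $m\in\M$. Take a countable invariant algebra that contains, for every finite symmetric $K$, a finite partition into $K$-separated sets.
Then $G$ acts freely on its Stone space, and $m$ defines an invariant measure there. Every free action weakly contains the Bernoulli
actions~\cite{AW}. So every law $P_*\mu$ is a limit of laws of Borel colorings of this space, and hence of clopen ones.

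(3) Let $T$ generate $\mZ$, and let $\mathbb{E}$ be the conditional expectation on the $H$-invariant sets. Property (T) gives \eqref{eq:gap} with
$\mathbb{E}f$ in place of $\mu(f)$. The argument of (1) then shows that $m(f)=m(\mathbb{E}f)$ for all $m\in\M$. If there are only finitely many
$H$-invariant sets, it follows that $\M=\{\mu\}$. Otherwise $T$ acts ergodically and aperiodically on the factor they define.

Given $P$ and $\U$, take $\ep$ and $\Delta$ from Lemma~\ref{lem:test} with $\eta=1$. Let $\Delta$ depend on coordinates in $H\times[-r,r]$.
For large $n$ consider
\[\operatorname*{ess\,inf}_Q\ \sum_{r\le i<n-r}\mathbb{E}(\Delta\circ Q^G\circ T^i),\]
where $Q$ ranges over all colorings with the alphabet of $P$. Replacing $Q$ by $Q\circ T$ shows that this function is $T$-invariant. So it is
constant, and by taking $Q=P$ we see that it is less than $\ep n$.

Partition $X$ into towers of heights $n$ and $n+1$ with $H$-invariant bases. Split the bases into countably many $H$-invariant sets, on each of
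which one coloring makes the sum less than $\ep n$, and use that coloring on the column above. For the resulting coloring $Q$, the sum of
$\mathbb{E}(\Delta\circ Q^G)$ along every column is at most $\ep n+4r+2\le2\ep n$. Hence $Q_*m\in\U$ for all $m\in\M$.
\end{proof}

We now show that the Jewett--Krieger theorem does not extend to all groups.

\begin{thm}\label{thm:no}
If $G$ maps onto the free group on two generators, then $G$ has a free ergodic action with no uniquely ergodic model.
\end{thm}
\begin{proof}
Let $\Omega$ be a Bernoulli action of the free group $\langle a,b\rangle$ with non-atomic base, and let $\Omega'$ be a non-trivial Bernoulli action
of $G$. The action of $G$ on $\Omega\times\Omega'$ satisfies \eqref{eq:gap} for some $F$ and $c$. Indeed, $\Omega$ has spectral gap, and the
representation on $L^2(\Omega\times\Omega')\ominus L^2(\Omega)$ is contained in a multiple of the regular representation of the non-amenable
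group $G$.

Take disjoint copies $\Omega_n$ of $\Omega$, with total masses $2^{-n}$ for $n\ge1$. Fix a small $\delta>0$. Let $s$ be a measure-preserving
involution that, for each $n$, exchanges a subset of $\Omega_n$ of measure $\delta4^{-n}$ with a subset of $\Omega_{n+1}$, and that fixes all other
points. Define a new action of the free group on $\bigsqcup_n\Omega_n$ by keeping $a$ and replacing $b$ with $b\circ s$. It is ergodic, because
$a$ is ergodic on each copy. So the diagonal action of $G$ on
\[X=\bigsqcup_nX_n,\qquad X_n=\Omega_n\times\Omega',\]
is free and ergodic. Let $\mu_n$ be the normalized restriction of $\mu$ to $X_n$. For each fixed $g\in G$, the old and the new action of $g$ agree
off a set of $\mu_n$-measure $O(\delta2^{-n})$.

Suppose that $X$ is identified with a uniquely ergodic model. Every limit point of $(\mu_n)$ is invariant, so $\mu_n\to\mu$. For a continuous
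$f$, inequality~\eqref{eq:gap} holds for $\mu_n$ up to an error that tends to zero. Hence it holds for $\mu$, first for continuous $f$ and then for
all $f\in L^2(\mu)$. For $f=1_{X_1}$ it gives $1/4\le O(\delta)$, which is false when $\delta$ is small.
\end{proof}

We end by returning to Banach proximality. The next result shows for which groups proximality and unique ergodicity have the consequence found
in \cite[Theorem~5.2]{LT}.

\begin{cor}
For a countably infinite group $G$ the following are equivalent:
\begin{enumerate}
\item in every proximal uniquely ergodic $G$-system, all pairs are Banach proximal;
\item every minimal proximal $G$-system is strongly proximal;
\item $G$ has no ICC quotient.
\end{enumerate}
\end{cor}
\begin{proof}
Assume (3). By~\cite{FTV} every minimal proximal $G$-system is a point, so (2) holds and every proximal system has a fixed point. If such a system
is uniquely ergodic, then its invariant measure is the mass at this point. The only invariant measure on its square is then a point mass on the
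diagonal, which gives (1).

Suppose that $G$ has an ICC quotient. By Theorem~\ref{thm:yes}, a non-trivial Bernoulli action of this quotient has a strictly ergodic proximal
model $(Y,\nu)$, which we regard as a $G$-system. It is not strongly proximal, since $\nu$ is invariant and is not a point mass. Moreover
$\nu\times\nu$ is ergodic and has full support, so almost every pair has a dense orbit in $Y\times Y$. No such pair is Banach proximal.
Thus (1) and (2) both fail.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} M. Ab\'ert and B. Weiss, \emph{Bernoulli actions are weakly contained in any free action},
Ergodic Theory Dynam. Systems, \textbf{33} (2013), 323--333.

\bibitem{C} A. Chambolle, \emph{Total variation minimization and a class of binary MRF models},
Lecture Notes in Comput. Sci., 3757, Springer, 2005, 136--152.

\bibitem{D} M. M. Day, \emph{Amenable semigroups}, Illinois J. Math., \textbf{1} (1957), 509--544.

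\bibitem{Ek} I. Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl., \textbf{47} (1974), 324--353.

\bibitem{El} G. Elek, \emph{Free minimal actions of countable groups with invariant probability measures},
Ergodic Theory Dynam. Systems, \textbf{41} (2021), 1369--1389.

\bibitem{FT} J. Frisch and O. Tamuz, \emph{Symbolic dynamics on amenable groups: the entropy of generic shifts},
Ergodic Theory Dynam. Systems, \textbf{37} (2017), 1187--1210.

\bibitem{FTV} J. Frisch, O. Tamuz and P. Vahidi Ferdowsi, \emph{Strong amenability and the infinite conjugacy class property},
Invent. Math., \textbf{218} (2019), 833--851.

\bibitem{FW} H. Furstenberg and B. Weiss, \emph{On almost 1-1 extensions}, Israel J. Math., \textbf{65} (1989), 311--322.

\bibitem{G76} S. Glasner, \emph{Proximal Flows}, Lecture Notes in Math., 517, Springer, 1976.

\bibitem{GTWZ} E. Glasner, T. Tsankov, B. Weiss and A. Zucker, \emph{Bernoulli disjointness},
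Duke Math. J., \textbf{170} (2021), 615--651.

\bibitem{HR} G. Hansel and J. P. Raoult, \emph{Ergodicity, uniformity and unique ergodicity},
Indiana Univ. Math. J., \textbf{23} (1973), 221--237.

\bibitem{J} R. I. Jewett, \emph{The prevalence of uniquely ergodic systems}, J. Math. Mech., \textbf{19} (1970), 717--729.

\bibitem{Ke} A. S. Kechris, \emph{Global Aspects of Ergodic Group Actions}, Math. Surveys Monogr., 160, Amer. Math. Soc., 2010.

\bibitem{K} W. Krieger, \emph{On unique ergodicity}, Proc. Sixth Berkeley Symposium on Mathematical Statistics and Probability,
Vol.~II, 1972, 327--346.

\bibitem{LP} L. Levine and Y. Peres, \emph{Strong spherical asymptotics for rotor-router aggregation and the divisible sandpile},
Potential Anal., \textbf{30} (2009), 1--27.

\bibitem{LT} J. Li and S. Tu, \emph{On proximality with Banach density one},
J. Math. Anal. Appl., \textbf{416} (2014), 36--51; arXiv:1312.4668.

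\bibitem{N} B. H. Neumann, \emph{Groups covered by permutable subsets}, J. London Math. Soc., \textbf{29} (1954), 236--248.

\bibitem{OW} D. Ornstein and B. Weiss, \emph{Entropy and isomorphism theorems for actions of amenable groups},
J. Anal. Math., \textbf{48} (1987), 1--141.

\bibitem{R} J. Rosenblatt, \emph{Uniqueness of invariant means for measure-preserving transformations},
Trans. Amer. Math. Soc., \textbf{265} (1981), 623--636.

\bibitem{S} K. Schmidt, \emph{Amenability, Kazhdan's property T, strong ergodicity and invariant means for ergodic group-actions},
Ergodic Theory Dynam. Systems, \textbf{1} (1981), 223--236.

\bibitem{W85} B. Weiss, \emph{Strictly ergodic models for dynamical systems}, Bull. Amer. Math. Soc., \textbf{13} (1985), 143--146.

\bibitem{W12} B. Weiss, \emph{Minimal models for free actions}, Contemp. Math., \textbf{567} (2012), 249--264.

\end{thebibliography}

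\end{document}
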